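\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{defi}{Definition}[section]
\newtheorem{cor}[defi]{Corollary}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\db}{\bar{\partial}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diag}{diag}

\title[Free energy and regular polygons]{Free energy of polynomial differentials and an extremal property of regular polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every rank, monomials are the only maximisers of the free energy of Hitchin's equation among polynomial $n$-differentials of given degree, and that in ranks two and three the free energy is convex and monotone under scaling. It follows that regular polygons uniquely maximise the renormalised area of maximal surfaces in anti-de Sitter space and of hyperbolic affine spheres.
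\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
A natural question about any Plateau problem is how the area of the solution depends on the contour. When the contour lies at infinity, the area must first be renormalised. For instance, a light-like polygon $\Delta$ with $2k$ vertices in the boundary of $AdS_{3}$ spans a unique maximal surface $S$, whose principal curvatures $\pm\lambda$ satisfy $0\le\lambda<1$ (\cite{Tam}). Subtracting the area of the flat metric defined by the second fundamental form leaves the finite quantity
\[
 \A(\Delta)=\int_{S}(1-\lambda)\,dA \ ,
\]
which Alday and Maldacena (\cite{AM}) introduced in their study of scattering amplitudes. In the same way, a convex polygon $P\subset\R\mathbb{P}^{2}$ determines a hyperbolic affine sphere with Blaschke metric $e^{u}|dz|^{2}$ and polynomial Pick differential $C$ (\cite{DW}), and we put $\A(P)=\int_{\C}(e^{u}-2^{1/3}|C|^{2/3})$.

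In \cite{AMSV} and \cite{HISS}, the difference $\A(\Delta)-\frac{7\pi}{12}(k-2)$ was identified with the free energy of a thermodynamic Bethe ansatz, hence with a multiple of an effective central charge in the sense of \cite{AlZam}. The regular polygon plays the role of the ultraviolet fixed point, and rescaling the second fundamental form plays that of the renormalisation group flow. The analogy with the $c$-theorem (\cite{Zam}) then predicts that $\A$ is monotone along the flow and largest at the regular polygon. The evidence comes from the closed formula for octagons (\cite{AM}), and from numerical solutions and expansions around the regular polygon (\cite{HISS2}). To our knowledge, the only bounds available for arbitrary polygons are $\frac{\pi}{2}(k-2)\le\A\le\pi(k-2)$, which follow from the Gauss--Bonnet formula as in \cite{Wolf}. We confirm the prediction, and obtain the optimal bounds:

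\begin{bigthm}\label{thm:A}
If $\Delta$ is a light-like polygon with $2k\ge6$ vertices, then
\[
 \frac{7\pi}{12}(k-2)\le\A(\Delta)\le\frac{\pi(k-2)(3k-2)}{4k} \ .
\]
If $P$ is a convex polygon with $k\ge4$ vertices, then
\[
 \frac{5\pi}{18}(k-3)\le\A(P)\le\frac{2\pi(k-3)(2k-3)}{9k} \ .
\]
In both cases the lower bound is the infimum, and the upper bound is attained exactly by the regular polygon.
\end{bigthm}

We do not use the Bethe ansatz. Theorem \ref{thm:A} is instead deduced from a statement about Higgs bundles of arbitrary rank $n\ge2$. A polynomial $n$-differential $q$ on $\C$ determines a cyclic Higgs field $\varphi\,dz$ with characteristic polynomial $y^{n}-q$, together with a diagonal harmonic metric. We call
\[
 \F(q)=\int_{\C}\big(|\varphi|^{2}-n|q|^{2/n}\big)
\]
the free energy of $q$. For $n\ge3$ it is, up to a factor, the renormalised area of the associated minimal plane in $\mathrm{SL}(n,\R)/\mathrm{SO}(n)$; the planes with $n=4$ are those of \cite{TW}. Set
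\[
 c_{n}(d)=\frac{\pi(n^{2}-1)}{24}\,\frac{d^{2}}{n+d} \ .
\]

\begin{bigthm}\label{thm:B}
Let $q$ be a polynomial $n$-differential of degree $d\ge1$, whose distinct roots have multiplicities $k_{1},\dots,k_{s}$. For $t>0$ let $f_{q}(t)=\F(t^{n/2}q)$.
\begin{itemize}
\item[i)] $\F(q)\le c_{n}(d)$, with equality if and only if $s=1$.
\item[ii)] $f_{q}(t)$ tends to $c_{n}(d)$ as $t\to0$ and to $\sum_{i}c_{n}(k_{i})$ as $t\to+\infty$. It lies below a convex non-increasing function with the same two limits.
\item[iii)] If $n=2$ or $n=3$, then $f_{q}$ is itself convex and non-increasing.
\end{itemize}
\end{bigthm}

When the roots are simple, the difference of the two limits is $\frac{\pi n}{24}\cdot\frac{(n-1)d(d-1)}{n+d}$. The second factor is the central charge of the coset $\mathrm{SU}(d)_{n}/\mathrm{U}(1)^{d-1}$, in agreement with \cite{HISS} for $n=2$. We do not know whether iii) holds for $n\ge4$.

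The main tool is a convexity property on closed surfaces. There the free energy of a polystable Higgs bundle is $\int(|\varphi|^{2}-\sum|\lambda_{i}|^{2})$, where the $\lambda_{i}$ are the eigenvalues of $\varphi$. For a point $a$ of the Hitchin base, let $M(a)$ be the maximum of the free energy on the fibre over $a$, and let $\sqrt{t}\cdot a$ be the point obtained by multiplying all eigenvalues by $\sqrt{t}$.

\begin{bigthm}\label{thm:C}
On a closed Riemann surface of genus at least two, the function $t\mapsto M(\sqrt{t}\cdot a)$ is convex and non-increasing for every $a$ in the $\mathrm{SL}(n,\C)$-Hitchin base.
\end{bigthm}

It is classical that the energy $\int|\varphi|^{2}$ grows under scaling (\cite{Hit1}), and for cyclic Higgs bundles this is even true pointwise (\cite{DL}). Theorem \ref{thm:C} bounds the growth from the other side. The idea of maximising over a fibre is suggested by the analogy, developed in \cite{GMN} and \cite{AMNP}, between the hyperk\"ahler geometry of Hitchin systems and the $tt^{*}$ geometry of \cite{CV}. In this analogy $M$ corresponds to the largest eigenvalue of the supersymmetric index, which Cecotti and Vafa proposed as a $c$-function.

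\subsection*{Outline of the paper}
Section \ref{sec:free} shows that the free energy concentrates near the zeros of the differential. Section \ref{sec:closed} contains the proof of Theorem \ref{thm:C} and a sum-of-squares identity in ranks two and three. In Section \ref{sec:homog} we bound the free energy of blow-up limits of maximisers. We prove Theorem \ref{thm:B} in Section \ref{sec:main}, by transplanting $q$ to a closed surface, and Theorem \ref{thm:A} in Section \ref{sec:appl}.

\section{Harmonic bundles and their free energy}\label{sec:free}
We compute in a local holomorphic coordinate $z$ and write $\partial=\partial_{z}$, $\db=\partial_{\bar z}$. Densities are integrated against the Lebesgue measure of $z$.

\subsection{The equations}
A harmonic bundle $\xi$ of rank $n$ is a Hermitian vector bundle with a unitary connection $\nabla$ and a Higgs field $\varphi\,dz$ such that
\begin{equation}\label{eq:hitchin}
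 \nabla_{\bar z}\varphi=0 \ , \qquad [\nabla_{z},\nabla_{\bar z}]+[\varphi,\varphi^{*}]=0 \ .
\end{equation}
With $|\varphi|^{2}=\tr(\varphi\varphi^{*})$, we define
\[
 \sigma=\sum_{i}|\lambda_{i}|^{2} \ , \qquad \delta=|\varphi|^{2}-\sigma\ge0 \ , \qquad \F(\xi)=\int\delta \ .
\]
Where the eigenvalues are distinct, let $\pi_{i}$ be the spectral projections of $\varphi$, and put $\tilde\varphi=\sum\bar\lambda_{i}\pi_{i}$ and $\eta=|\varphi^{*}-\tilde\varphi|$. Since $\tilde\varphi$ commutes with $\varphi$ and $\tr(\varphi\tilde\varphi)=\sigma$, we have
\begin{equation}\label{eq:eta}
 \delta=\tr\big(\varphi(\varphi^{*}-\tilde\varphi)\big)\le|\varphi|\eta \ , \qquad |[\varphi,\varphi^{*}]|\le2|\varphi|\eta \ .
\end{equation}

\begin{prop}[{\cite{Sim1}, \cite[Section 2]{Moc}}]\label{prop:est}
Consider a harmonic bundle of rank $n$ on the unit disc.
\begin{itemize}
\item[i)] If $|\lambda_{i}|\le\Lambda$ for all $i$, then $|\varphi|\le C(n)(1+\Lambda)$ on $\{|z|\le1/2\}$.
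\item[ii)] Let $\zeta_{1},\dots,\zeta_{n}\in\C$ satisfy $\beta=\min_{i\ne j}|\zeta_{i}-\zeta_{j}|\ge1$ and $|\zeta_{i}|\le K\beta$. If $|\lambda_{i}-\zeta_{i}|\le\beta/100$ on the disc, then $|\pi_{i}-\pi_{i}^{*}|\le Ce^{-c\beta}$ at the origin, where $C,c>0$ depend only on $n$ and $K$.
\end{itemize}
\end{prop}

We say that $\xi$ \emph{lies over} a holomorphic $n$-differential $q$ if $\det(y-\varphi)=y^{n}-q$. The basic example is the \emph{cyclic} harmonic bundle on $\bigoplus_{i=1}^{n}K^{(n+1)/2-i}$. In the standard frame, $\varphi e_{i}=e_{i+1}$ for $i<n$ and $\varphi e_{n}=qe_{1}$, and the metric is $\diag(e^{w_{i}})$ with $\sum w_{i}=0$. Equation \eqref{eq:hitchin} becomes
\begin{equation}\label{eq:toda}
 \partial\db w_{i}=E_{i-1}-E_{i} \ ,
\end{equation}
where $E_{i}=e^{w_{i+1}-w_{i}}$ for $0<i<n$ and $E_{0}=E_{n}=|q|^{2}e^{w_{1}-w_{n}}$. This system has exactly one solution on a closed surface of genus at least two (\cite{Bar}), and exactly one on $\C$ when $q$ is a non-zero polynomial (\cite{LM}). We denote its free energy by $\F(q)$.

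From now on, a \emph{pair} $(X,q)$ is either a closed surface of genus at least two with $q\ne0$, or $\C$ with a non-constant polynomial. Let $\rho$ be the distance to the zeros of $q$ in the complete flat metric $|q|^{2/n}$. A point with $\rho>0$ is the centre of an immersed Euclidean disc of radius $\rho$ on which $q=dw^{n}$. Proposition \ref{prop:est} thus gives constants, depending only on $n$, such that every harmonic bundle over $q$ satisfies
\begin{equation}\label{eq:decay}
 |\varphi|^{2}\le C\sigma \quad\text{and}\quad \delta+\eta^{2}\le C\sigma e^{-c\rho} \qquad\text{on } \{\rho\ge\rho_{0}\} \ .
\end{equation}
For the cyclic bundle, $|\varphi|^{2}=\sum_{i=1}^{n}E_{i}$ and $\prod_{i=1}^{n}E_{i}=|q|^{2}$. So on $\C$ the ratio of the arithmetic and geometric means of the $E_{i}$ tends to $1$, and
\begin{equation}\label{eq:asym}
 E_{i}/|q|^{2/n}\to1 \qquad\text{as } |z|\to+\infty \ .
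\end{equation}

\subsection{Concentration near the zeros}
Let $B_{R}=\{|z|<R\}$.

\begin{defi}
A sequence of pairs $(X_{j},q_{j})$ \emph{splits} into the non-constant polynomials $p_{1},\dots,p_{m}$ if there are radii $R_{j}\to+\infty$ and conformal embeddings $\iota_{j,l}:B_{R_{j}}\to X_{j}$, $1\le l\le m$, with disjoint images, such that $\iota_{j,l}^{*}q_{j}\to p_{l}\,dz^{n}$ locally uniformly and, for some fixed $R$, all the zeros of $q_{j}$ lie in $\bigcup_{l}\iota_{j,l}(B_{R})$.
\end{defi}

\begin{lemma}\label{lm:split}
Suppose that $(X_{j},q_{j})$ splits into $p_{1},\dots,p_{m}$, and let $\xi_{j}$ lie over $q_{j}$. Along a subsequence and up to unitary gauge, $\iota_{j,l}^{*}\xi_{j}$ converges smoothly on compact sets to a harmonic bundle $\xi^{l}$ over $p_{l}$. Moreover,
\begin{equation}\label{eq:tail}
 \lim_{R\to+\infty}\limsup_{j\to+\infty}\int_{X_{j}\setminus\bigcup_{l}\iota_{j,l}(B_{R})}(\delta+\eta^{2})=0 \ ,
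\end{equation}
so that $\F(\xi_{j})\to\sum_{l}\F(\xi^{l})$. For the cyclic bundles, $\F(q_{j})\to\sum_{l}\F(p_{l})$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:est} i), the Higgs fields, hence the curvatures, are locally bounded in each chart. Uhlenbeck compactness and elliptic regularity give the subsequence.

Every point is joined to a nearest zero by a straight segment. The flat area of $\{\rho\le T\}$ is therefore at most $\Theta T^{2}/2$, where $\Theta$ is the sum of the cone angles, which is bounded in $j$. By \eqref{eq:decay}, the integral of $\delta+\eta^{2}$ over $\{\rho\ge T\}$ tends to zero as $T\to+\infty$, uniformly in $j$. Since the metrics $|p_{l}|^{2/n}$ are complete, for each $T$ there is $R$ such that $\{\rho\le T\}\subset\bigcup_{l}\iota_{j,l}(B_{R})$ for large $j$. This proves \eqref{eq:tail}.

In the cyclic case, the functions $\log E_{i}$, $0<i<n$, are locally bounded above and have locally bounded Laplacian. They are bounded below at any point where $p_{l}\ne0$, because $\prod_{i=1}^{n} E_{i}=|q_{j}|^{2}$. By the Harnack inequality they are locally bounded. Every limit thus solves \eqref{eq:toda} for $p_{l}$, and we conclude by uniqueness.
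\end{proof}

\section{Convexity on closed surfaces}\label{sec:closed}
In this section $X$ is a closed Riemann surface of genus at least two.

\subsection{The maximum on a Hitchin fibre}
An infinitesimal deformation of a harmonic bundle is a pair $Y=(\psi,\alpha)$, where $\psi\,dz$ is the variation of the Higgs field and $\alpha\,d\bar z$ that of the holomorphic structure. We put $|Y|^{2}=|\psi|^{2}+|\alpha|^{2}$. An endomorphism $V$ gives the trivial deformation
\[
 \D V=([V,\varphi],-\nabla_{\bar z}V) \ .
\]
We call $Y$ \emph{harmonic} if it solves the elliptic system
\begin{equation}\label{eq:harm}
 \nabla_{\bar z}\psi+[\alpha,\varphi]=0 \ , \qquad \nabla_{z}\alpha+[\psi,\varphi^{*}]=0 \ .
\end{equation}
The second equation says that $Y$ is $L^{2}$-orthogonal to every $\D V$.

We use the following properties of the moduli space $\mathcal{M}$ of polystable $\mathrm{SL}(n,\C)$-Higgs bundles (\cite{Hit1}, \cite{Hit2}, \cite{Lau}, \cite{Sim2}).
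\begin{itemize}
\item[a)] $\mathcal{M}$ is irreducible, and $\mu=\frac12\int|\varphi|^{2}$ is continuous on it. The Hitchin map is proper and surjective, and all its fibres have half the dimension of $\mathcal{M}$. In particular, it is an open map.
\item[b)] The stable locus is a hyperk\"ahler manifold for the $L^{2}$-metric on harmonic deformations. We denote by $I,J,K$ its complex structures, where $I$ is that of Higgs bundles. The flow $\varphi\mapsto e^{\tau}\varphi$ is $I$-holomorphic, it multiplies $\omega_{J}+i\omega_{K}$ by $e^{\tau}$, and its generator $G$ is the gradient of $\mu$.
\item[c)] A generic point of the base has a smooth spectral curve. Its fibre is then a compact $I$-complex submanifold of the stable locus, which is Lagrangian for $\omega_{J}+i\omega_{K}$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The integral $\int\sigma$ is a continuous function on the base, so $M$ is continuous by a). We may therefore assume that the spectral curve of $a$ is smooth.

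Since $G$ is $I$-holomorphic, $\Hess\mu$ is $I$-invariant. Evaluating the identity $\mathcal{L}_{G}\omega_{J}=\omega_{J}$ on $(u,Ju)$, we find
\begin{equation}\label{eq:hess}
 \Hess\mu(u,u)+\Hess\mu(Ju,Ju)=\|u\|^{2} \ .
\end{equation}
Let $\xi$ maximise $\mu$ on the fibre over $\sqrt{t_{0}}\cdot a$. At $\xi$ the vector $G$ is normal to the fibre. As the fibre is $\omega_{J}$-Lagrangian and $I$-complex, both $u=JG$ and $Iu$ are tangent to it. The second fundamental form of a complex submanifold takes opposite values on $(u,u)$ and $(Iu,Iu)$. Hence the second derivative test on the fibre gives
\[
 2\Hess\mu(JG,JG)=\Hess\mu(u,u)+\Hess\mu(Iu,Iu)\le0 \ .
\]
By \eqref{eq:hess}, $\Hess\mu(G,G)\ge\|G\|^{2}$ at $\xi$. Along the orbit of $\xi$ we have $\mu_{\tau}=\|G\|^{2}$ and $\mu_{\tau\tau}=2\Hess\mu(G,G)$. In terms of $t=t_{0}e^{2\tau}$, this means that
\[
 \mu_{tt}=\frac{\mu_{\tau\tau}-2\mu_{\tau}}{4t^{2}}\ge0 \qquad\text{at } t=t_{0} \ .
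\]
Now $\int\sigma$ is linear in $t$. Thus the continuous function $M(\sqrt{t}\cdot a)$ is touched from below, at every $t_{0}$, by a smooth function whose second derivative at $t_{0}$ is non-negative. Such a function is convex: after adding $\epsilon t^{2}$ and any affine function, it has no local maximum.

By Proposition \ref{prop:est} and \eqref{eq:eta}, the density $\delta/t$ is bounded for $t\ge1$. It tends to zero as $t\to+\infty$ wherever the eigenvalues are distinct, and both statements are uniform on the fibres. So $M(\sqrt{t}\cdot a)=o(t)$, and a convex function with this property is non-increasing.
\end{proof}

\begin{cor}\label{cor:Y}
Suppose that $\xi$ maximises $\F$ on a Hitchin fibre, smooth or not. Then there is a Hermitian endomorphism $V$ such that $Y=(\varphi,0)+\D V$ is harmonic and $\int_{X}(|Y|^{2}-\sigma)\le0$.
\end{cor}
\begin{proof}
On each stable summand of $\xi$, the normalised harmonic metric $h_{\tau}$ of $e^{\tau}\varphi$ depends smoothly on $\tau$. Let $V=\frac12h^{-1}\dot h$ at $\tau=0$, so that $Y$ is the variation in a unitary gauge. The first equation in \eqref{eq:harm} is immediate. By \eqref{eq:hitchin} and the Jacobi identity, the left-hand side of the second one is Hermitian, and its vanishing is the derivative of \eqref{eq:hitchin}. Therefore, at $\tau=0$,
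\[
 \frac{d\F}{d\tau}=2\int\big(\Re\tr(\psi\varphi^{*})-\sigma\big)=2\int(|Y|^{2}-\sigma) \ .
\]
If $a$ is the image of $\xi$, Theorem \ref{thm:C} gives $\F(e^{\tau}\xi)\le M(e^{\tau}\cdot a)\le M(a)=\F(\xi)$ for $\tau\ge0$. So this derivative is non-positive.
\end{proof}

\subsection{Quadratic and cubic differentials}
In low rank, convexity also holds along the cyclic solutions themselves.

\begin{prop}\label{prop:squares}
Let $n\in\{2,3\}$ and let $q\ne0$ be a holomorphic $n$-differential on $X$. Then $t\mapsto\F(t^{n/2}q)$ is convex.
\end{prop}
\begin{proof}
Put $m=n-1$, $\gamma=2/m$, $H=E_{1}$ and $L=E_{0}$. For $n=3$, uniqueness gives $E_{2}=E_{1}$. So in both cases
\begin{equation}\label{eq:vortex}
 \partial\db\log H=\gamma(H-L) \ , \qquad L=t^{n}|q|^{2}H^{-m} \ , \qquad |\varphi|^{2}=mH+L \ .
\end{equation}
The solution is smooth in $t$ by the implicit function theorem. We introduce
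\[
 f=\gamma(H-L) \ , \qquad f_{1}=\gamma(H+mL) \ , \qquad f_{2}=\gamma(H-m^{2}L) \ .
\]
Away from the zeros of $q$, the function $\ell=L/H$ satisfies $\partial\db\log\ell=-nf$. The strong maximum principle gives $\ell<1$, that is $f>0$.

Let a dot denote $t\,\partial_{t}$, and set $v=1-\dot H/H$. Then $\dot L=(1+mv)L$ and
\begin{equation}\label{eq:v}
 \partial\db v=f_{1}v-f \ , \qquad \dot f=f-f_{1}v \ , \qquad \dot f_{1}=f_{1}-f_{2}v \ .
\end{equation}
Looking at a minimum of $v$, we see that $v>0$. The quantity $U=\frac{\gamma}{m}\int|\varphi|^{2}$ satisfies $\dot U=U-\int fv$. Differentiating the first equation in \eqref{eq:v} and testing it against $v$, we get $\int f\dot v=\int(\dot fv-\dot f_{1}v^{2})$. Hence
\begin{equation}\label{eq:second}
 t^{2}U_{tt}=\int(-2fv+3f_{1}v^{2}-f_{2}v^{3})=\int(-2|\partial v|^{2}+f_{1}v^{2}-f_{2}v^{3}) \ .
\end{equation}

We write the last integral as a sum of squares. Let
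\[
 p=\frac{f_{1}}{f}=\frac{1+m\ell}{1-\ell} \ , \qquad \nu=p^{2}-\frac{f_{2}}{f}=\frac{n^{2}\ell}{(1-\ell)^{2}} \ .
\]
From $f=\gamma H(1-\ell)$ and the equation for $\log \ell$ we obtain
\[
 \partial\db\log f=pf-\frac{|\partial\ell|^{2}}{\ell(1-\ell)^{2}}=pf-\frac{|\partial p|^{2}}{\nu} \ ,
\]
where the last term extends smoothly across the zeros of $q$. Consider the smooth vector field $b\,\partial_{z}$ with $b=-\db v/f$. It satisfies $\partial b+b\,\partial\log f=1-pv$. Applying $\db$, we find
\[
 f^{-1}\partial(f\,\db b)=-\db(pv)-b\,\partial\db\log f \ .
\]
Since $f\bar b=-\partial v$, integration by parts gives
\begin{align*}
 \int vf|\db b|^{2}
 &=\int(\partial v)^{2}\,\db b-\int v\,\partial v\,\db(pv)+\int\frac{v|\partial v|^{2}}{f}\,\partial\db\log f\\
 &=\int2(pv-1)|\partial v|^{2}-T-\int\frac{v|\partial v|^{2}|\partial p|^{2}}{f\nu} \ ,
\end{align*}
where
\[
 T=\int v^{2}\,\partial v\,\db p=-\int\big(2pv|\partial v|^{2}+fp^{2}v^{3}-f_{1}v^{2}\big)
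\]
is real. On the other hand,
\[
 \int\frac{v}{f\nu}\,\big|f\nu v+\partial v\,\db p\big|^{2}=\int f\nu v^{3}+2T+\int\frac{v|\partial v|^{2}|\partial p|^{2}}{f\nu} \ .
\]
Adding these two non-negative integrals and substituting the values of $T$ and $\nu$, we obtain exactly the right-hand side of \eqref{eq:second}. So $U$ is convex in $t$. As $\int\sigma$ is linear in $t$, the claim follows.
\end{proof}

\section{From maximisers to homogeneous solutions}\label{sec:homog}
We now study harmonic bundles on $\C$ lying over a monomial $z^{d}$, $d\ge1$. Put
\[
 \kappa=\frac{n}{n+d} \ , \qquad W=\kappa z\varphi \ , \qquad Z=(\nabla_{z}W,[\varphi^{*},W]) \ .
\]
The eigenvalues of $W$ are primitives of those of $\varphi$. Since $W$ is holomorphic and commutes with $\varphi$, it follows from \eqref{eq:hitchin} that $Z$ satisfies \eqref{eq:harm}.

\subsection{Homogeneous solutions}
\begin{defi}
A harmonic bundle over $z^{d}$ is \emph{homogeneous} if there is a Hermitian endomorphism $V$ such that $Z=(\varphi,0)+\D V$, that is,
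\begin{equation}\label{eq:homog}
 \kappa z\nabla_{z}\varphi=(1-\kappa)\varphi+[V,\varphi] \ , \qquad \nabla_{\bar z}V=\kappa z[\varphi,\varphi^{*}] \ .
\end{equation}
\end{defi}

These are the equations of an integrable harmonic bundle in $tt^{*}$ geometry (\cite{CV}, \cite{Her}, \cite{Sab}). For $n$ and $d$ coprime, such rotation-invariant solutions and their regularised norms are studied in \cite{FN}. We need a bound valid for all $n$ and $d$.

\begin{prop}\label{prop:homog}
Every homogeneous harmonic bundle $\xi$ over $z^{d}$ satisfies $\F(\xi)\le c_{n}(d)$. Moreover, $\F(z^{d})=c_{n}(d)$.
\end{prop}
\begin{proof}
Fix a ray from the origin, parameterised by $r=|z|$, and a parallel unitary frame along it. Then \eqref{eq:homog} gives
\[
 \kappa r\varphi'=(1-\kappa)\varphi+[V,\varphi] \ , \qquad V'=2\kappa r[\varphi,\varphi^{*}] \ .
\]
By \eqref{eq:eta} and \eqref{eq:decay}, $V$ has a limit $V(\infty)$. The function $\sigma=nr^{2d/n}$ satisfies $\kappa r\sigma'=2(1-\kappa)\sigma$, so
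\[
 (|V|^{2})'=4\kappa r\tr([V,\varphi]\varphi^{*})=2\kappa^{2}(r^{2}\delta)'-4\kappa r\delta \ .
\]
Integrating,
\begin{equation}\label{eq:poho}
 4\kappa\int_{0}^{\infty}\delta\,r\,dr=|V(0)|^{2}-|V(\infty)|^{2} \ .
\end{equation}

Let $v_{1}\ge\dots\ge v_{n}$ be the eigenvalues of $V(0)$, with orthonormal eigenvectors $u_{i}$. Since $V-V(0)=O(r^{2})$, Levinson's theorem (\cite[Chapter 3]{CL}) provides solutions $s_{i}=r^{v_{i}/\kappa}(u_{i}+o(1))$, as $r\to0$, of the equation $\kappa rs'=Vs$. Call an index $i$ \emph{wide} if $v_{i}-v_{i+1}>1-\kappa$, and in that case let $\Pi_{i}(r)$ be the orthogonal projection onto the span of $s_{1}(r),\dots,s_{i}(r)$.

If $s$ is a solution, so is $r^{-(1-\kappa)/\kappa}\varphi s$. For $s=s_{j}$ with $j\le i$ and $i$ wide, this new solution is $o(r^{v_{i+1}/\kappa})$, hence it is a combination of $s_{1},\dots,s_{i}$. The image of $\Pi_{i}$ is therefore $\varphi$-invariant. Using also $\kappa r\Pi_{i}'=(1-\Pi_{i})V\Pi_{i}+\Pi_{i}V(1-\Pi_{i})$, we obtain
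\[
 \tr(\Pi_{i}V)'=\frac{2}{\kappa r}|(1-\Pi_{i})V\Pi_{i}|^{2}+2\kappa r|\Pi_{i}\varphi(1-\Pi_{i})|^{2}\ge0 \ .
\]
Define
\[
 \Xi(r)=c\,\mathrm{Id}+\sum_{i\ \mathrm{wide}}(v_{i}-v_{i+1}-1+\kappa)\,\Pi_{i}(r) \ ,
\]
with $c\in\R$ chosen so that $V^{\flat}=V(0)-\Xi(0)$ is traceless. The projections are nested, so $|\Xi|$ is constant. Since $\tr V$ is constant, $\tr(\Xi V)$ is non-decreasing. Thus
\[
 |V(r)|^{2}\ge2\tr(\Xi V)(r)-|\Xi|^{2}\ge2\tr(\Xi V)(0)-|\Xi|^{2}=|V(0)|^{2}-|V^{\flat}|^{2} \ .
\]
Consecutive eigenvalues of $V^{\flat}$ differ by at most $1-\kappa$, whence
\[
 |V^{\flat}|^{2}\le\frac{(1-\kappa)^{2}}{n}\sum_{i<j}(j-i)^{2}=(1-\kappa)^{2}\,\frac{n(n^{2}-1)}{12} \ .
\]
Integrating \eqref{eq:poho} over all rays, we conclude that
\[
 \F(\xi)\le\frac{\pi(1-\kappa)^{2}}{2\kappa}\cdot\frac{n(n^{2}-1)}{12}=c_{n}(d) \ .
\]

Finally, the solution of \eqref{eq:toda} for $z^{d}$ is radial by uniqueness. Put $\tilde w_{i}=w_{i}+\frac{d}{n}(n+1-2i)\log r$. Substitution shows that \eqref{eq:homog} holds with
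\[
 V=\diag\Big(\frac{\kappa r}{2}\,\tilde w_{i}'\Big)=\diag\Big(\kappa z\,\partial w_{i}+(1-\kappa)\big(\tfrac{n+1}{2}-i\big)\Big) \ .
\]
By \eqref{eq:asym}, $\tilde w_{i}\to0$ at infinity, which forces $V(\infty)=0$. Now \eqref{eq:poho} gives $\F(z^{d})=c_{n}(d)$.
\end{proof}

\subsection{Limits of maximisers}
For a holomorphic $n$-differential $q$ on a closed surface, we write $M(q)$ for the value of $M$ at the characteristic polynomial $y^{n}-q$. In the next proof, a primitive of the eigenvalues turns an error term into a divergence; a similar device appears in rank two in \cite{DN}.

\begin{prop}\label{prop:limit}
Let $X$ be closed, and suppose that $(X,q_{j})$ splits into the monomials $z^{d_{1}},\dots,z^{d_{m}}$. Then $M(q_{j})\to\sum_{l}c_{n}(d_{l})$.
\end{prop}
\begin{proof}
We have $M(q_{j})\ge\F(q_{j})\to\sum c_{n}(d_{l})$. For the opposite inequality, let $\xi_{j}$ realise $M(q_{j})$. By Lemma \ref{lm:split} and Proposition \ref{prop:homog}, it is enough to show that the limits $\xi^{l}$ along any convergent subsequence are homogeneous. Let $Y_{j}=(\varphi_{j},0)+\D V_{j}$ be given by Corollary \ref{cor:Y}.

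We first pass $Y_{j}$ to the limit, omitting the index $j$. Since $\psi=\varphi+[V,\varphi]$ and $[\varphi,\tilde\varphi]=0$, away from the zeros of $q$ we have
\begin{equation}\label{eq:trace}
 \tr(\psi\tilde\varphi)=\sigma \ .
\end{equation}
Together with \eqref{eq:eta}, this yields
\[
 |\psi|^{2}-\sigma=|\psi-\varphi|^{2}+\delta+2\Re\tr\big((\psi-\varphi)(\varphi^{*}-\tilde\varphi)\big) \ ,
\]
and therefore
\begin{equation}\label{eq:lower}
 |Y|^{2}-\sigma\ge\tfrac12|\D V|^{2}-2\eta^{2} \ .
\end{equation}
The integrals of $\eta^{2}$ over $\{\rho\ge\rho_{0}\}$ and of $|\varphi|^{2}$ over $\{\rho\le\rho_{0}\}$ are bounded in $j$. As $\int(|Y|^{2}-\sigma)\le0$, it follows that $\int_{X}|\D V_{j}|^{2}$ is bounded. By ellipticity of \eqref{eq:harm}, along a subsequence $Y_{j}$ converges smoothly on compact sets, in the $l$-th chart, to a harmonic deformation $Y^{l}$ of $\xi^{l}$. The limit satisfies \eqref{eq:trace}, and $Y^{l}-(\varphi,0)\in L^{2}(\C)$. By \eqref{eq:lower} and \eqref{eq:tail}, each $|Y^{l}|^{2}-\sigma$ has integrable negative part and
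\begin{equation}\label{eq:sum}
 \sum_{l}\int_{\C}(|Y^{l}|^{2}-\sigma)\le0 \ .
\end{equation}

Next we identify $Y=Y^{l}$. The first equation in \eqref{eq:harm} shows that the pointwise Hermitian product of $Y$ and $Z$ is $\db\tr(\psi W^{*})$. In the same way, $|Z|^{2}=\partial\db|W|^{2}$. Since $\db(\kappa\bar z\sigma)=\sigma=\partial\db(\kappa^{2}|z|^{2}\sigma)$, we obtain
\[
 |Y-Z|^{2}=|Y|^{2}-\sigma-2\kappa\Re\,\db\big(\bar z(\tr(\psi\varphi^{*})-\sigma)\big)+\kappa^{2}\partial\db(|z|^{2}\delta) \ .
\]
By \eqref{eq:trace}, $|\tr(\psi\varphi^{*})-\sigma|\le|\psi|\eta$. Moreover $\psi-\varphi\in L^{2}$, while $\eta$ and $\delta$ decay faster than any power of $|z|$. Integrating against a cut-off $\chi(z/R)$ and letting $R\to+\infty$, we get
\[
 \int_{\C}|Y-Z|^{2}=\int_{\C}(|Y|^{2}-\sigma) \ .
\]
Hence \eqref{eq:sum} forces $Y^{l}=Z$ for every $l$.

We now know that $\D V_{j}\to Z-(\varphi,0)$ in each chart, but $V_{j}$ may be unbounded. Along a subsequence, the eigenvalues of $V_{j}(0)$ fall into groups, with bounded differences inside a group and diverging differences between groups. As $V_{j}$ is Hermitian, $\nabla V_{j}$ is locally bounded. So on any compact set, for large $j$, the groups define orthogonal spectral projections $P_{j}^{a}$. Choose an eigenvalue $c_{j}^{a}$ of $V_{j}(0)$ in each group, and consider the locally bounded endomorphisms $V_{j}'=V_{j}-\sum_{a}c_{j}^{a}P_{j}^{a}$.

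For a function $F$, the entries of $\D F(V_{j})$ in an eigenbasis of $V_{j}$ are those of $\D V_{j}$ multiplied by the divided differences of $F$. It follows that $\D P_{j}^{a}\to0$, that $\D V_{j}'$ and $\D V_{j}$ have the same diagonal blocks, and that the off-diagonal blocks of $\D V_{j}'$ tend to zero. By the Arzel\`a--Ascoli theorem we may assume that $P_{j}^{a}\to P^{a}$ and $V_{j}'\to V$. The orthogonal projections $P^{a}$ are parallel and commute with $\varphi$, so $Z-(\varphi,0)$ is block diagonal. Thus $\D V=Z-(\varphi,0)$, and $\xi^{l}$ is homogeneous.
\end{proof}

\section{Proof of the main result}\label{sec:main}
After a linear change of coordinate, we can write $q=\prod_{i=1}^{s}(z-z_{i})^{k_{i}}dz^{n}$. Fix a closed Riemann surface $X$ of genus $g$ so large that
\[
 N=n(2g-2)-d\ge2g+1 \ ,
\]
and a local coordinate $z$ centred at a point of $X$. For small $\epsilon\ge0$, let $D_{\epsilon}$ be the divisor $\sum k_{i}[\epsilon z_{i}]$. The line bundles $K^{n}(-D_{\epsilon})$ are very ample, and their spaces of sections have constant dimension. By Bertini's theorem there is an $n$-differential $Q_{0}=(z^{d}+\cdots)dz^{n}$ whose other $N$ zeros are simple. We extend it to a continuous family $Q_{\epsilon}\in H^{0}(K^{n}(-D_{\epsilon}))$. Near $z=0$,
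\[
 Q_{\epsilon}=g_{\epsilon}(z)\prod_{i}(z-\epsilon z_{i})^{k_{i}}\,dz^{n} \ , \qquad g_{\epsilon}\to g_{0} \ , \qquad g_{0}(0)=1 \ .
\]
Put $q_{\epsilon}=\epsilon^{-(n+d)}Q_{\epsilon}$. In the coordinate $z/\epsilon$, this differential converges to $q$. Rescaling at the zeros, we see that along any sequence of parameters:
\begin{itemize}
\item[1)] for fixed $t$ and $\epsilon\to0$, $t^{n/2}q_{\epsilon}$ splits into $t^{n/2}q$ and $N$ copies of $z$;
\item[2)] for $T\to+\infty$, $TQ_{0}$ splits into $z^{d}$ and $N$ copies of $z$;
\item[3)] for $t\to+\infty$ and $\epsilon\to0$, $t^{n/2}q_{\epsilon}$ splits into $z^{k_{1}},\dots,z^{k_{s}}$ and $N$ copies of $z$.
\end{itemize}

\begin{prop}\label{prop:majorant}
The function
\[
 \Phi(t)=\limsup_{\epsilon\to0}M(t^{n/2}q_{\epsilon})-Nc_{n}(1)
\]
is convex and non-increasing on $(0,+\infty)$. It satisfies $f_{q}\le\Phi\le c_{n}(d)$, and it tends to $\sum_{i}c_{n}(k_{i})$ as $t\to+\infty$.
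\end{prop}
\begin{proof}
Convexity and monotonicity follow from Theorem \ref{thm:C}, as they are preserved by upper limits. By 1), Lemma \ref{lm:split} and Proposition \ref{prop:homog},
\begin{equation}\label{eq:local}
 f_{q}(t)=\lim_{\epsilon\to0}\F(t^{n/2}q_{\epsilon})-Nc_{n}(1) \ ,
\end{equation}
so $f_{q}\le\Phi$. Given $t$ and $T$, Theorem \ref{thm:C} shows that $M(t^{n/2}q_{\epsilon})\le M(TQ_{\epsilon})$ for small $\epsilon$. Since $M$ is continuous, $\Phi(t)\le M(TQ_{0})-Nc_{n}(1)$. Letting $T\to+\infty$ and using 2) and Proposition \ref{prop:limit}, we get $\Phi\le c_{n}(d)$. The limit at infinity follows from 3) and the same proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The pairs $(\C,t^{n/2}q)$ split into $z^{d}$ as $t\to0$, and into $z^{k_{1}},\dots,z^{k_{s}}$ as $t\to+\infty$. Lemma \ref{lm:split} and Proposition \ref{prop:homog} give the two limits of $f_{q}$, and Proposition \ref{prop:majorant} completes the proof of ii).

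In particular, $\F(q)\le\Phi(1)\le c_{n}(d)$, with equality if $s=1$. Conversely, suppose that $\F(q)=c_{n}(d)$. Then $\Phi=c_{n}(d)$ on $(0,1]$. Being convex and non-increasing, $\Phi$ is constant, and so $\sum_{i}c_{n}(k_{i})=c_{n}(d)$. Since $c_{n}(k)/k$ is strictly increasing, this forces $s=1$. This proves i).

If $n\in\{2,3\}$, then $f_{q}$ is convex by \eqref{eq:local} and Proposition \ref{prop:squares}. A bounded convex function on $(0,+\infty)$ is non-increasing, which gives iii).
\end{proof}

\section{Application}\label{sec:appl}
We translate Theorem \ref{thm:B} into geometry by means of two known correspondences.

By \cite{Tam}, the classes of light-like polygons with $2k$ vertices are in bijection with those of polynomial quadratic differentials $q$ of degree $k-2$. The maximal surface has metric $2e^{2u}|dz|^{2}$, where $2\,\partial\db u=e^{2u}-e^{-2u}|q|^{2}$, and $\lambda=e^{-2u}|q|$. A light-like polygon is encoded by two ideal $k$-gons, and we call it regular if both are regular. The bijection is compatible with the cyclic change of marking, so the regular polygon corresponds to $z^{k-2}dz^{2}$.

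By \cite{DW}, the projective classes of convex $k$-gons are in bijection with those of polynomial cubic differentials $C$ of degree $k-3$, and the regular polygon corresponds to $z^{k-3}dz^{3}$. The Blaschke metric $e^{u}|dz|^{2}$ solves $4\,\partial\db u=2e^{u}-4e^{-2u}|C|^{2}$.

\begin{lemma}\label{lm:area}
Let $n\in\{2,3\}$, let $q$ be a polynomial of degree $d\ge1$, and let $H=E_{1}$. Then
\[
 n\int_{\C}\big(H-|q|^{2/n}\big)=\F(q)+\frac{\pi(n-1)d}{2n} \ .
\]
\end{lemma}
\begin{proof}
In the notation of \eqref{eq:vortex}, $n(H-|q|^{2/n})=\delta+(H-L)$. The density $H-L$ is an entry of $[\varphi^{*},\varphi]$, so it is integrable. By \eqref{eq:asym}, $\log H=\frac{2d}{n}\log|z|+O(1)$ at infinity. Taking averages over circles, we obtain $\gamma\int(H-L)=\int\partial\db\log H=\pi d/n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For a light-like polygon, $H=e^{2u}/2$ solves \eqref{eq:vortex} for the differential $q/2$, of degree $d=k-2$. Lemma \ref{lm:area} gives
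\[
 \A(\Delta)=4\int_{\C}\big(H-|q/2|\big)=2\F(q/2)+\frac{\pi d}{2} \ .
\]
For a convex polygon, $H=e^{u}/2$ solves \eqref{eq:vortex} for the differential $C/2$, of degree $d=k-3$, and
\[
 \A(P)=2\int_{\C}\big(H-|C/2|^{2/3}\big)=\frac23\F(C/2)+\frac{2\pi d}{9} \ .
\]
By Theorem \ref{thm:B}, in both cases $\A$ is non-increasing when the differential is scaled up, and
\[
 d\,c_{n}(1)\le\sum_{i}c_{n}(k_{i})\le\F\le c_{n}(d) \ .
\]
The upper bound is attained only by the class of the monomial, that is, by the regular polygon. The lower bound is approached by scaling any polynomial with simple roots. Substituting $c_{2}(d)=\frac{\pi d^{2}}{8(d+2)}$ and $c_{3}(d)=\frac{\pi d^{2}}{3(d+3)}$ gives the stated constants.
\end{proof}

\end{document}
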